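\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Sharp bounds and uniqueness of positive solutions for power and logarithmic Schr\"odinger equations without reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study positive solutions of $-\Delta u=f(u)$ in dimension $N\ge2$, for $f(t)=t\log t^2$ and for $f(t)=t^p-t$ with any subcritical $p>1$. Let $Q$ be the radial ground state. We prove that every positive solution in $\R^N$, whatever its number of bumps, satisfies $u\le Q(0)$, and that $Q^{-1}(u)$ is $1$-Lipschitz. The same holds on complete manifolds with nonnegative Ricci curvature and in convex domains with the Neumann condition. Equality at one point forces $u$ to be the ground state. We also extend the Gidas--Ni--Nirenberg--Kwong classification of finite energy solutions to all convex cones and all smooth uniformly convex norms, where no reflection is available. Both results follow from a differential identity built from the ground state, which need not be explicit.
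\end{abstract}

\section{Introduction}

The subject of this article is the set of positive solutions of the Schr\"odinger equation
$$
-\Delta u=f(u) \eqno{(P)}
$$
in dimension $N\ge2$, where $f$ is one of the following nonlinearities:
\begin{itemize}
\item[$(f1)$] $f(t)=t\log t^2$;
\item[$(f2)$] $f(t)=t^p-t$, with $1<p<2^*-1$.
\end{itemize}
In both cases $(P)$ has a positive radial solution $Q(|x|)$ in $\R^N$ such that $Q'<0$ on $(0,\infty)$ and $Q,Q'$ decay exponentially. Under $(f1)$ we take the Gausson $Q(r)=e^{(N-r^2)/2}$. For $(f2)$, see \cite{St,BL}. We fix one such $Q$ and call it the ground state. Its uniqueness will not be used.

Many positive solutions of Schr\"odinger equations consist of several bumps. Ding and Tanaka \cite{DT} for the power nonlinearity, and Alves and Ji \cite{AJ} for the logarithm, found $2^k-1$ of them when a deepening potential has $k$ wells. Without a potential, $(P)$ still has solutions with infinitely many copies of $Q$, arranged periodically \cite{Da} or along rays \cite{Ma}. Two basic questions arise. How large can a positive solution be? Can finitely many bumps stay in equilibrium when no potential holds them?

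On the first question, Pol\'a\v cik, Quittner and Souplet \cite{PQS} deduced a universal bound under $(f2)$ from the Liouville theorem of Gidas and Spruck \cite{GS}. Their blow-up argument does not identify the constant. Modica's estimate \cite{Mo} compares a bounded solution with one-dimensional solutions, and so it does not detect $Q$. Under $(f1)$, the sharp bound $u\le e^{N/2}$ is essentially known from estimates of Li--Yau type; see \cite{CFL}.

On the second question, Gidas, Ni and Nirenberg \cite{GNN} and Kwong \cite{Kw} showed that under $(f2)$ the translates of $Q$ are the only positive solutions in $\R^N$ with finite energy. For $(f1)$, see \cite{ST,DMS}. The symmetry step uses moving planes, which are not available in a general cone or for an anisotropic operator. Berestycki and Pacella \cite{BP} adapted the method to planar sectors. Isoperimetric arguments apply to minimizers and to certain nonnegative nonlinearities \cite{LPT,DPV}. Ciraolo, Figalli and Roncoroni \cite{CFR} obtained the full classification in convex cones, with anisotropic norms, for the critical Sobolev equation, whose ground state is explicit. To our knowledge, the corresponding problem for $(f2)$ has remained open.

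Our first result answers the first question.

\begin{theorem}\label{T1}
Assume $(f1)$ or $(f2)$. Let $M$ be either a complete connected $N$-dimensional Riemannian manifold without boundary and with $\Ric\ge0$, or the closure of a smooth convex domain $\Omega\subset\R^N$. Let $u\in C^2(M)$ be a positive solution of $(P)$, with $\partial_\nu u=0$ on $\partial\Omega$ in the second case. Then
\begin{equation}\label{main}
u\le Q(0)\qquad\text{and}\qquad |\nabla u|\le \big|Q'\big(Q^{-1}(u)\big)\big|\qquad\text{in } M .
\end{equation}
If equality holds in either inequality at some point, then $M$ is $\R^N$ or a half-space, and $u=Q(|x-x_0|)$ for some $x_0$.
\end{theorem}

No boundedness, decay or energy condition is imposed. Under $(f2)$, the theorem appears to be new even for $M=\R^N$. After scaling, it gives an optimal bound and a Harnack inequality for the Neumann problem studied by Ni and Takagi \cite{NT}.

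\begin{corollary}
Let $\Omega$ be bounded, smooth and convex, and let $\varepsilon>0$ and $1<p<2^*-1$. Every positive solution of $-\varepsilon^2\Delta u+u=u^p$ in $\Omega$, $\partial_\nu u=0$ on $\partial\Omega$, satisfies
$$
Q\Big(Q^{-1}(u(z))+\frac{|x-z|}{\varepsilon}\Big)\le u(x)<Q(0),\qquad\forall\,x,z\in\overline\Omega .
$$
\end{corollary}

For the second question, we assume:
\begin{itemize}
\item[$(H1)$] $\Sigma\subset\R^N$ is a nonempty open convex cone with vertex at the origin, possibly $\R^N$;
\item[$(H2)$] $H$ is a norm of class $C^2(\R^N\setminus\{0\})$, and $D^2(H^2)$ is positive definite there.
\end{itemize}
Let $H_0$ be the dual norm, put $A=\nabla(H^2/2)$, and consider
$$
\left\{\begin{array}{ll}
-\dv A(\nabla u)=f(u)&\mbox{in }\Sigma,\\
A(\nabla u)\cdot\nu=0&\mbox{on }\partial\Sigma .
\end{array}\right. \eqno{(P_\Sigma)}
$$

\begin{definition}
We call $u\in W^{1,2}(\Sigma)$ a finite energy solution of $(P_\Sigma)$ if $u\ge0$, $u\not\equiv0$, $uf(u)\in L^1(\Sigma)$ and
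\begin{equation}\label{weak}
\int_\Sigma A(\nabla u)\cdot\nabla v\,dx=\int_\Sigma f(u)v\,dx,\qquad\forall\,v\in C_0^\infty(\R^N).
\end{equation}
\end{definition}

\begin{theorem}\label{T2}
Assume $(H1)$, $(H2)$, and $(f1)$ or $(f2)$. The finite energy solutions of $(P_\Sigma)$ are exactly the functions
$$
u(x)=Q\big(H_0(x-x_0)\big),\qquad\text{where } \Sigma+\R x_0=\Sigma .
$$
In particular, the solution is unique if $\Sigma$ contains no line.
\end{theorem}

No regularity of $\partial\Sigma$ is needed. For $\Sigma=\R^N$ and the Euclidean norm, we obtain one proof of both the symmetry and the uniqueness theorems quoted above, with no reflection and no shooting argument.

For the logarithm, Theorem \ref{T1} also leads to a classification of the solutions studied by Dancer \cite{Da}, which decay in only some variables. Under $(f2)$, Gui, Malchiodi and Xu \cite{GMX} proved axial symmetry for such solutions.

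\begin{theorem}\label{T3}
Assume $(f1)$, and write $x=(x',x'')\in\R^m\times\R^n$, with $m\ge1$ and $n\in\{1,2\}$. Let $u\in C^2(\R^N)$ be a positive solution of $(P)$ that tends to $0$ as $|x'|\to\infty$, uniformly in $x''$. Then
$$
u(x)=e^{(m-|x'-x_0'|^2)/2}\,v(x'')
$$
for some $x_0'$, where $v$ solves $(P)$ in $\R^n$. If $n=1$, then $u$ is a Gausson or is periodic in $x''$.
\end{theorem}

Our method belongs to the line of Obata \cite{Ob}, Gidas and Spruck \cite{GS}, and Bakry and \'Emery \cite{BE}; see also \cite{CFR,DELM}. There, a power or the logarithm of the ground state is a paraboloid, and the same function of $u$ is taken as the new unknown. Under $(f1)$, our identity is the Bakry--\'Emery computation. Under $(f2)$, no such formula for $Q$ exists. We therefore write $u=\Phi(w)$, where $\Phi(|x|^2/2)=Q(|x|)$, and continue $\Phi$ to negative values of its argument. Inverting a radial model in this way resembles the pseudo-radial functions of \cite{ABM}. The main point is that there is an exact identity for $w$ (Lemma \ref{identity}) whose sign depends on a single function $k$ of one variable. Below the height $Q(0)$, the positivity of $k$ turns out to be the sign property of the Erbe--Tang function \cite{ET} used by Pucci, Serrin and Tang \cite{PS,ST} for radial uniqueness.

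The identity does not have the right boundary sign under the Dirichlet condition. Thus we do not prove Dancer's uniqueness conjecture in convex domains. For $-\Delta u=u^p$, that conjecture was recently settled in the plane \cite{BCDT,CLPZZ} and is open for $N\ge3$.

Section 2 constructs the auxiliary function. Sections 3, 4 and 5 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\vspace{0.3cm}
\noindent\textbf{Notation:}
\begin{itemize}
\item $F(t)=\int_0^tf$. We set $2^*=\frac{2N}{N-2}$ for $N\ge3$ and $2^*=\infty$ for $N=2$.
\item $c$ and $C$ are positive constants that may change from line to line.
\item For a vector field $Y$, $(DY)Y$ is the derivative of $Y$ along $Y$, and
$$
J(Y)=(DY)Y-(\dv Y)Y,\qquad \sigma(Y)=\tr\big((DY)^2\big)-(\dv Y)^2,
$$
$$
\mathcal D(Y)=\tr\big((DY)^2\big)-\tfrac1N(\dv Y)^2 .
$$
For smooth $Y$, Bochner's formula reads $\dv J(Y)=\sigma(Y)+\Ric(Y,Y)$.
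\end{itemize}

\section{An auxiliary function built from the ground state}

\subsection{The continued profile}

\begin{lemma}\label{profile}
The function $\Phi(s)=Q(\sqrt{2s})$ extends to a smooth bijection $\Phi:(-s_*,\infty)\to(0,\infty)$, where $0<s_*\le\infty$, such that $\Phi'<0$, $\Phi''>0$ and
\begin{equation}\label{ode}
2s\Phi''+N\Phi'+f(\Phi)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Under $(f1)$, take $\Phi(s)=e^{N/2-s}$. Assume $(f2)$. Since $Q$ has a maximum at the origin and $Q\not\equiv1$, we have $Q(0)>1$. Let $\widehat Q$ be the maximal solution of
$$
\widehat Q''+\frac{N-1}{r}\widehat Q'=f(\widehat Q),\qquad \widehat Q(0)=Q(0),\quad \widehat Q'(0)=0 .
$$
As $f$ is positive and increasing on $(1,\infty)$, we have $\widehat Q'\ge f(Q(0))r/N$. Hence $\widehat Q$ increases to $+\infty$. Put $\Phi(s)=\widehat Q(\sqrt{-2s})$ for $s<0$. On both sides of $0$, equation \eqref{ode} holds, and
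$$
\Phi'(s)=-\frac12\int_0^1\tau^{N/2-1}f(\Phi(\tau s))\,d\tau .
$$
By induction, $\Phi$ is smooth across $0$. Also $\Phi'(0)=-f(Q(0))/N<0$, so $\Phi'<0$ everywhere.

If $\Phi(s)\le1$, then $s>0$ and \eqref{ode} gives $\Phi''(s)>0$. If $\Phi(s)>1$, then $\Phi>1$ between $0$ and $s$, and
$$
\Phi''(s)=-\frac12\int_0^1\tau^{N/2}f'(\Phi(\tau s))\Phi'(\tau s)\,d\tau>0 .\qedhere
$$
\end{proof}

For $t>0$, define
$$
S(t)=\Phi^{-1}(t),\qquad y(t)=-\Phi'(S(t)),\qquad a(t)=y'(t),\qquad \rho(t)=\int_0^ty .
$$
Then $S'=-1/y$ and $\Phi''(S)=ay$, so $y$, $a$ and $\rho$ are positive. Equation \eqref{ode} gives
\begin{equation}\label{two}
2Say=Ny-f,\qquad (N-1)\rho=Sy^2+F .
\end{equation}
The second identity holds because both sides have the same derivative and vanish as $t\to0$. We also set
$$
\beta=\frac{\rho}{y^2},\qquad \mu=a\beta,\qquad k=N-2(N-1)\mu,\qquad \ell=\sqrt{1+2S^+}.
$$
Direct differentiation and \eqref{two} yield
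\begin{equation}\label{three}
\beta'=\frac{1-2\mu}{y},\qquad \Big(\frac\rho y\Big)'=1-\mu,\qquad Sy^2k=(N-1)\frac{\rho f}{y}-NF .
\end{equation}
Under $(f1)$, we have $S=\frac N2-\log t$, $y=t$, $\rho=t^2/2$, $\beta=\mu=\frac12$ and $k=1$.

\subsection{The sign of $k$}

The next proof adapts the Pohozaev argument of \cite{ST}, and it also covers $t\ge Q(0)$.

\begin{lemma}\label{sign}
We have $k(t)>0$ for every $t>0$.
\end{lemma}

\begin{proof}
Only $(f2)$ needs a proof. Put $\gamma_0=\frac{N-2}{2}$ and, for $t\ne1$,
$$
K(t)=\frac{NF(t)}{tf(t)}=\frac{N}{p+1}-\frac{N(p-1)}{2(p+1)}\,\frac1{t^{p-1}-1}.
$$
The function $K$ is increasing on $(0,1)$ and on $(1,\infty)$, and $K>N/2$ on $(0,1)$.

For $\gamma\in\R$, let $D_\gamma(s)=(N-1)\rho(t)-\gamma t\,y(t)$, where $t=\Phi(s)$. By \eqref{two},
$$
2sD_\gamma'+ND_\gamma=\Lambda_\gamma,\qquad\text{where}\quad
\Lambda_\gamma(s)=2(\gamma-\gamma_0)sy^2+NF(t)-\gamma tf(t).
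$$
For $t\neq1$, the last two terms equal $tf(t)(K(t)-\gamma)$. Integrating from $0$, we obtain
\begin{equation}\label{from0}
D_\gamma(s)=\frac12\int_0^1\tau^{N/2-1}\Lambda_\gamma(\tau s)\,d\tau .
\end{equation}
Since $s^{N/2}D_\gamma(s)\to0$ as $s\to\infty$, we also have
\begin{equation}\label{frominf}
D_\gamma(s)=-\frac12\int_1^\infty\tau^{N/2-1}\Lambda_\gamma(\tau s)\,d\tau\qquad\text{for } s>0 .
\end{equation}
Now fix $t$ and let $s=S(t)$. For $t\ne1$, the last identity in \eqref{three} becomes
\begin{equation}\label{kD}
s\,y^3k=f(t)\,D_{K(t)}(s).
\end{equation}

\noindent\emph{Case 1: $t\le1$.} Here $s>0$. If $t=1$, then $sy^2k=-NF(1)>0$. If $t<1$, take $\gamma=K(t)>\gamma_0$. On $(0,t)$ we have $f<0$ and $K<\gamma$, so $\Lambda_\gamma>0$ on $(s,\infty)$. By \eqref{frominf}, $D_\gamma(s)<0$. As $f(t)<0$, \eqref{kD} gives $k>0$.

\smallskip
\noindent\emph{Case 2: $t>1$ and $K(t)\le\gamma_0$.} Then $NF(z)-\gamma_0zf(z)<0$ for every $z\in(0,t)$. In other words, $\Lambda_{\gamma_0}<0$ on $(s,\infty)$. If $s\le0$, then \eqref{from0} and \eqref{frominf} give opposite signs for $D_{\gamma_0}(1)$. Hence $s>0$, and this also shows that $K(Q(0))>\gamma_0$. By \eqref{frominf}, $D_{K(t)}(s)\ge D_{\gamma_0}(s)>0$. Thus $k>0$.

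\smallskip
\noindent\emph{Case 3: $t>1$ and $\gamma:=K(t)>\gamma_0$.} Suppose $s\ne0$. For $0<\tau<1$ we have $\Phi(\tau s)>1$, and $K(\Phi(\tau s))-\gamma$ has the sign of $s$. Therefore \eqref{from0} and \eqref{kD} give
$$
y^3k\ge f(t)\big(K(t)-\gamma_0\big)\int_0^1\tau^{N/2}\Phi'(\tau s)^2\,d\tau>0 .
$$
Since $K(Q(0))>\gamma_0$, this bound extends by continuity to $s=0$.
\end{proof}

\begin{lemma}\label{bounds}
For all $t>0$,
$$
k\ge c,\qquad c\le\mu<1,\qquad \beta\le \frac ty\le C\ell .
$$
For $0<t\le\frac12$, we also have $\ell\le C|\log t|$ and $y\le Ct$.
\end{lemma}

\begin{proof}
This is clear under $(f1)$, so assume $(f2)$. Lemma \ref{sign} gives $\mu<\frac{N}{2(N-1)}\le1$. Since $y$ is increasing, $\rho\le ty$, that is, $\beta\le t/y$. By continuity, it remains to study $t\to0$ and $t\to\infty$. L'Hospital's rule shows that
\begin{equation}\label{lh}
\text{if}\quad \frac{at}{y}\to\alpha>0,\quad\text{then}\quad \frac{\rho}{ty}\to\frac1{1+\alpha}\quad\text{and}\quad\mu\to\frac{\alpha}{1+\alpha}.
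\end{equation}

Let $t=Q(r)\to0$. The positive function $z=-Q'/Q$ solves
$$
z'=z^2-1-\frac{N-1}{r}z+Q^{p-1}.
$$
If $|z-1|\ge\delta$ at a point far enough out, then $z$ blows up or becomes negative. Hence $z\to1$. Since $y=-Q'(r)/r$, it follows that $ry/t\to1$ and $r/|\log t|\to1$. As $2S=r^2$, the first identity in \eqref{two} gives $at/y\to1$. Thus $\mu\to\frac12$ and $k\to1$, and the bounds hold near $0$.

Let $t\to\infty$. Then $S\le-c$ and $|S|y^2=F-(N-1)\rho\le F$, so $y=O(t^{(p+1)/2})$. Because $p>1$, we get $y=o(f)$ and $\rho=o(F)$. Hence
$$
\frac{at}{y}=\frac{t(f-Ny)}{2(F-(N-1)\rho)}\to\frac{p+1}{2}>1 .
$$
In particular $t/y$ is eventually decreasing. By \eqref{lh},
$$
\mu\to\frac{p+1}{p+3},\qquad k\to\frac{N+2-(N-2)p}{p+3}>0 .\qedhere
$$
\end{proof}

\subsection{A pointwise identity}

Given a positive function $u$, we write $w=S(u)$, and we evaluate $y,a,\rho,\beta,\mu,k,\ell$ at $u$. Then
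\begin{equation}\label{grads}
\nabla u=-y\nabla w,\qquad \nabla\rho=-\frac\rho\beta\nabla w,\qquad\nabla\beta=(2\mu-1)\nabla w .
\end{equation}

\begin{lemma}\label{identity}
Let $Y$ be a vector field, and put $h=Y\cdot\nabla w$ and $\Xi=(h-2w)/\beta$. Suppose that
\begin{equation}\label{hyp}
\dv(yY)=f(u)\qquad\text{and}\qquad \nabla w\cdot(DY)Y=\tfrac12\,Y\cdot\nabla h .
\end{equation}
Then $\dv Y=N+\mu\Xi$, and
\begin{equation}\label{vec}
\tfrac12\nabla h-(\dv Y)\nabla w=\tfrac\beta2\nabla\Xi-\big(N-1+\tfrac\Xi2\big)\nabla w .
\end{equation}
Moreover,
\begin{equation}\label{key}
\rho\,\sigma(Y)+\nabla\rho\cdot J(Y)+\dv\Big(\rho\big(N-1+\tfrac\Xi2\big)Y\Big)
=\rho\Big(\mathcal D(Y)+\frac{k\mu}{2N}\,\Xi^2+\frac k2\,\Xi\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{hyp} reads $y\dv Y-ayh=f(u)$. By \eqref{two},
$$
\dv Y=N+a(h-2w)=N+\mu\Xi .
$$
Differentiating $h=2w+\beta\Xi$ and using \eqref{grads}, we obtain \eqref{vec}.

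Write $q=N-1+\Xi/2$. Taking the product of \eqref{vec} with $Y$ and using \eqref{hyp}, we find $\nabla w\cdot J(Y)=\frac\beta2Y\cdot\nabla\Xi-qh$. Therefore
$$
\nabla\rho\cdot J(Y)=-\frac\rho2Y\cdot\nabla\Xi+\frac{\rho qh}{\beta},\qquad
\dv(\rho qY)=\frac\rho2Y\cdot\nabla\Xi-\frac{\rho qh}{\beta}+\rho q\dv Y .
$$
Since $\sigma(Y)=\mathcal D(Y)-\frac{N-1}{N}(\dv Y)^2$, the left side of \eqref{key} equals
$$
\rho\,\mathcal D(Y)+\rho\,(\dv Y)\Big(q-\frac{N-1}{N}\dv Y\Big)=\rho\,\mathcal D(Y)+\rho\,(N+\mu\Xi)\,\frac{k\,\Xi}{2N}.\qedhere
$$
\end{proof}

Only first derivatives of $Y$ enter this proof. It is therefore valid almost everywhere for the Sobolev vector fields of Section 4.

\section{Proof of Theorem \ref{T1}}

By elliptic regularity, $u$ is smooth. The field $Y=\nabla w$ satisfies \eqref{hyp}, and
$$
|\nabla w|^2=2w+\beta\Xi .
$$
By \eqref{vec}, $J(Y)+(N-1+\frac\Xi2)Y=\frac\beta2\nabla\Xi$. Bochner's formula shows that the left side of \eqref{key} is $\frac12\dv(\rho\beta\nabla\Xi)-\rho\Ric(Y,Y)$. Using \eqref{grads}, we arrive at
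\begin{equation}\label{pde}
\beta\Delta\Xi-2(1-\mu)\nabla w\cdot\nabla\Xi=2\mathcal D(Y)+2\Ric(Y,Y)+k\,\Xi\Big(1+\frac{\mu\Xi}{N}\Big).
\end{equation}
Here $\mathcal D(Y)$ is the squared norm of the trace-free part of $D^2w$. By Lemma \ref{bounds}, the right side is at least $c\,\Xi(1+\Xi)$ wherever $\Xi>0$.

Fix an interior point $o$ and let $d=\operatorname{dist}(\cdot,o)$. We have $\Delta d^2\le2N$. By Calabi's argument \cite{Ca}, we may treat $d^2$ as smooth at the maximum points below. If $M=\overline\Omega$, convexity and the Neumann condition give $\partial_\nu|\nabla w|^2\le0$. Hence
\begin{equation}\label{bdry}
\partial_\nu\Xi\le0\quad\text{and}\quad\partial_\nu d^2>0\qquad\text{on }\partial\Omega .
\end{equation}

\begin{lemma}\label{upper}
The function $\Xi$ is bounded above.
\end{lemma}

\begin{proof}
Let $R\ge1$ and $\zeta=1-d^2/R^2$. Suppose that $\zeta^4\Xi$ has a positive maximum on $\{d\le R\}$ at a point $x$. By \eqref{bdry}, $x$ is an interior point. Put $X=1+\Xi(x)$.

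On a minimizing geodesic from $o$ to $x$ we have $\zeta\ge\zeta(x)$, and so $\Xi\le\Xi(x)$. By Lemma \ref{bounds}, along this geodesic
$$
|\nabla w|^2\le\ell^2+C\ell X,\qquad |\nabla\ell|\le\frac{|\nabla w|}{\ell}\le CX^{1/2}.
$$
Consequently, at $x$,
$$
\beta\le C\ell\le CRX^{1/2},\qquad |\nabla w|\le CRX^{3/4},
$$
where $C$ may depend on $u(o)$ but not on $R$. The first and second order conditions for $\log\Xi+4\log\zeta$ give
$$
|\nabla\Xi|\le\frac{C\,\Xi}{R\zeta},\qquad \Delta\Xi\le\frac{C\,\Xi}{R^2\zeta^2}\qquad\text{at }x .
$$
Inserting these bounds in \eqref{pde} and dividing by $\Xi$, we get
$$
X\le C\big(X^{1/2}\zeta^{-2}+X^{3/4}\zeta^{-1}\big).
$$
Thus $\zeta^4X\le C$ at $x$, and so $\zeta^4\Xi\le C$ on $\{d\le R\}$. Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemma \ref{upper} gives $|\nabla w|\le C\ell$, and hence $|\nabla\ell|\le C$. It follows that
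$$
\beta+|\nabla w|\le C(1+d).
$$
Let $\psi=\log(1+d^2)$, so that $|\nabla\psi|\le C/(1+d)$ and $\Delta\psi\le 2N/(1+d^2)$. For $\varepsilon>0$, the function $\Xi-\varepsilon\psi$ attains its maximum at a point $x_\varepsilon$, which is interior by \eqref{bdry}. There the left side of \eqref{pde} is at most $C\varepsilon$. Hence $\Xi(x_\varepsilon)\le C\varepsilon$, and $\Xi\le\varepsilon(C+\psi)$ on $M$. Letting $\varepsilon\to0$, we conclude that $\Xi\le0$, that is,
\begin{equation}\label{lip}
|\nabla w|^2\le2w .
\end{equation}
In particular $w\ge0$, which means $u\le Q(0)$. Moreover $\sqrt{2w}=Q^{-1}(u)$, and $y\sqrt{2w}=|Q'(Q^{-1}(u))|$. This proves \eqref{main}, and it shows that $Q^{-1}(u)$ is $1$-Lipschitz.

Equality at a point in either part of \eqref{main} implies $\Xi=0$ at that point. In \eqref{pde}, the coefficient $k(1+\mu\Xi/N)$ of $\Xi$ is locally bounded. The strong maximum principle, Hopf's lemma and \eqref{bdry} then give $\Xi\equiv0$. Thus $\mathcal D(Y)=0$ and $\Delta w=N$, so the Hessian of $w$ is the metric.

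If $M$ has no boundary, it is Euclidean space by Tashiro's theorem \cite{Ta}. In both cases, equality in \eqref{lip} now gives $w=|x-x_0|^2/2$. If $\partial\Omega\neq\emptyset$, the Neumann condition says that $x-x_0$ is tangent to $\partial\Omega$. Then $\Omega$ is a smooth cone with vertex $x_0$, hence a half-space.
\end{proof}

\section{Proof of Theorem \ref{T2}}

By $(H2)$, the map $A$ is odd, homogeneous of degree one, Lipschitz and strongly monotone. Its inverse is $\nabla(H_0^2/2)$, and
$$
\xi\cdot A(\xi)=H^2(\xi)=H_0^2(A(\xi)).
$$
If $v\in W^{2,2}_{\rm loc}$ and $X=A(\nabla v)$, then almost everywhere $DX=B\,D^2v$, with $B$ symmetric and $cI\le B\le CI$. Thus $DX$ is similar to the symmetric matrix $B^{1/2}(D^2v)B^{1/2}$. Consequently
\begin{equation}\label{alg}
\tr\big((DX)^2\big)\ge c|DX|^2,\qquad \mathcal D(X)\ge0,
\end{equation}
and $\mathcal D(X)=0$ only where $DX$ is a multiple of $I$.

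Let $u$ be a finite energy solution, and write
$$
Z=A(\nabla u),\qquad e=H^2(\nabla u).
$$
Integrals are over $\Sigma$ unless stated otherwise. Quotients by $u$ are taken to be zero where $u=0$.

\subsection{Regularity up to the boundary}

\begin{lemma}\label{reg}
The function $u$ is bounded and continuous in $\Sigma$, and $f(u)$ and $F(u)/u$ belong to $L^2(\Sigma)$.
\end{lemma}

\begin{proof}
Since $uf(u)\in L^1$, density and a cut-off argument extend \eqref{weak} to all $v\in W^{1,2}(\Sigma)$ with $|v|\le Cu$. The Sobolev inequality holds in $\Sigma$, and $f(t)\le Ct^q$ for some $q\in(1,2^*-1)$. Moser's iteration and De Giorgi's theorem therefore give boundedness and continuity. This completes the proof under $(f2)$.

Under $(f1)$, let $\phi(t)=\min\{(\log\frac1t)^+,j\}$. Then $(t\phi(t))'\ge-1$. Testing with $u\phi(u)$, we get
$$
2\int u^2\phi(u)^2\le-\int f(u)\,u\,\phi(u)\le\int e .
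$$
Letting $j\to\infty$, we find $u\log u\in L^2$.
\end{proof}

In particular, \eqref{weak} holds for all $v\in W^{1,2}(\Sigma)$. The next lemma uses approximation by smooth convex domains, as in \cite{Gr,CFR}.

\begin{lemma}\label{reilly}
We have $Z,\nabla u\in W^{1,2}(\Sigma)$ and $e/u\in L^2(\Sigma)$. If $\varphi=\phi(u)$, where $\phi\ge0$ is smooth and vanishes near $0$, then
\begin{equation}\label{R}
\int\big(\varphi\,\sigma(Z)+\nabla\varphi\cdot J(Z)\big)\le0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_j$ be bounded smooth convex domains increasing to $\Sigma$, and let $G=f(u)+u\in L^2$. Let $u_j\in W^{1,2}(\Omega_j)$ solve
$$
-\dv A(\nabla u_j)+u_j=G\ \text{ in }\Omega_j,\qquad A(\nabla u_j)\cdot\nu=0\ \text{ on }\partial\Omega_j .
$$
Then $u_j\in W^{2,2}(\Omega_j)$. Indeed, difference quotients control the interior and tangential derivatives of $\nabla u_j$, and the equation together with strong monotonicity controls the remaining one. Put $Z_j=A(\nabla u_j)$. We extend $u_j$, $\nabla u_j$, $Z_j$ and $DZ_j$ by zero outside $\Omega_j$.

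\smallskip
\noindent\emph{Step 1: convergence.} Testing with $u_j$ shows that $(u_j,\nabla u_j)$ is bounded in $L^2$. Along a subsequence it converges weakly to $(\bar u,\nabla\bar u)$, with $\bar u\in W^{1,2}(\Sigma)$. Testing with $u_j-u$, we obtain
$$
c\,\|u_j-u\|^2_{W^{1,2}(\Omega_j)}\le\int_{\Omega_j}\big(f(u)(u_j-u)-Z\cdot\nabla(u_j-u)\big).
$$
The right side tends to $0$, by \eqref{weak} with $v=\bar u-u$. Hence $Z_j\to Z$ and $\dv Z_j=u_j-G\to\dv Z$ in $L^2(\Sigma)$.

\smallskip
\noindent\emph{Step 2: the inequality for smooth $\varphi$.} A smooth field $X$ tangent to $\partial\Omega_j$ satisfies $J(X)\cdot\nu=-\mathrm{II}(X,X)\le0$, where $\mathrm{II}$ is the second fundamental form. Such fields are dense among the tangent fields of class $W^{1,2}$. The divergence theorem therefore gives
\begin{equation}\label{Rj}
\int_{\Omega_j}\big(\varphi\,\sigma(Z_j)+\nabla\varphi\cdot J(Z_j)\big)\le0,\qquad 0\le\varphi\in C^1_0(\R^N).
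\end{equation}
Taking $\varphi=1$ on $\Omega_j$ and using \eqref{alg}, we see that $DZ_j$ is bounded in $L^2$. Thus $Z\in W^{1,2}(\Sigma)$ and $DZ_j\rightharpoonup DZ$. Also $\nabla u=A^{-1}(Z)\in W^{1,2}(\Sigma)$.

All terms in \eqref{Rj} converge, except possibly $\int\varphi\tr((DZ_j)^2)$. If $\varphi$ has compact support in $\Sigma$, then \eqref{Rj} is an equality for large $j$, and the same equality holds for $Z$. So this term converges for such $\varphi$. Its integrand is nonnegative, so for general $\varphi$ it is lower semicontinuous. This proves \eqref{R} for $0\le\varphi\in C_0^1(\R^N)$.

\smallskip
\noindent\emph{Step 3: conclusion.} Let $e_j=\min\{e,j\}$. Since $e=H_0^2(Z)$, we have $|Z\cdot\nabla e_j|\le Ce_j|DZ|$. Testing \eqref{weak} with $e_j/(u+\varepsilon)$, we find
$$
\int\frac{e_j^2}{(u+\varepsilon)^2}\le\int\frac{e\,e_j}{(u+\varepsilon)^2}
=\int\frac{Z\cdot\nabla e_j+e_j\dv Z}{u+\varepsilon}\le C\int\frac{e_j|DZ|}{u+\varepsilon}.
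$$
Therefore $e/u\in L^2$. As $u$ is bounded, $Z\in L^4$ and $J(Z)\in L^{4/3}$. Finally, $\phi(u)\in W^{1,4}\cap L^\infty$. It is the limit, in $W^{1,4}(\Sigma)$ and almost everywhere, of uniformly bounded nonnegative functions in $C_0^1(\R^N)$. This gives \eqref{R}.
\end{proof}

\subsection{Two integral relations}

On the open set $\{u>0\}$, put
$$
Y=A(\nabla w)=-Z/y .
$$
Then $Y\in W^{1,2}_{\rm loc}$ and $h=H_0^2(Y)$, so $\nabla h=2(DY)^T\nabla w$. Hence \eqref{hyp} holds. By \eqref{two},
\begin{equation}\label{Xi}
\rho\,\Xi=e-2S(u)y^2=e+2F(u)-2(N-1)\rho .
\end{equation}
Since $\rho\le uy\le Cu^2$, this function is integrable.

\begin{lemma}\label{zero}
We have $\displaystyle\int_{\{u>0\}}k\rho\,\Xi=0$.
\end{lemma}

\begin{proof}
The function $\rho/y$ lies between $0$ and $t$ and has the bounded derivative $1-\mu$. Testing \eqref{weak} with $(\rho/y)(u)$ gives
$$
\int(1-\mu)e=\int\frac{\rho f(u)}{y}.
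$$
Now $k=2(N-1)(1-\mu)-(N-2)$. By \eqref{Xi} and the last identity in \eqref{three},
$$
\int k\rho\,\Xi=\int ke-2\int S(u)y^2k=2N\int F(u)-(N-2)\int e .
$$
The right side vanishes by the Pohozaev identity. To justify that identity here, test \eqref{weak} with $\psi(x/R)\,x\cdot\nabla u$, where $\psi\in C_0^\infty(\R^N)$ equals $1$ near $0$. This is allowed by Lemma \ref{reilly}. Use $Z\cdot\nabla(x\cdot\nabla u)=e+\frac12x\cdot\nabla e$, integrate by parts with $x\cdot\nu=0$ on $\partial\Sigma$, and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{ineq}
We have $\displaystyle\int_{\{u>0\}}\rho\Big(\mathcal D(Y)+\frac{k\mu}{2N}\,\Xi^2\Big)\le-\frac12\int_{\{u>0\}}k\rho\,\Xi$.
\end{lemma}

\begin{proof}
For a scalar function $\psi$, expansion gives
$$
J(\psi Z)=\psi^2J(Z),\qquad \sigma(\psi Z)=\psi^2\sigma(Z)+\nabla(\psi^2)\cdot J(Z).
$$
With $\psi=-1/y$, we obtain
$$
\rho\,\sigma(Y)+\nabla\rho\cdot J(Y)=\beta\,\sigma(Z)+\nabla\beta\cdot J(Z).
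$$
Also, by \eqref{Xi}, $\rho(N-1+\frac\Xi2)Y=-\frac1y\big(\frac e2+F(u)\big)Z$.

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $R\ge1$, put $\eta=\chi(R^{-1}\log\frac1u)$. We apply \eqref{R} with $\varphi=\eta\beta$, and we test \eqref{weak} with
$$
v=\frac\eta y\Big(\frac e2+F(u)\Big).
$$
This test function is admissible by density, since $v\in L^2\cap W^{1,4/3}$, $Z\in L^4$ and $f(u)\in L^2$. Combining the two relations with \eqref{key}, we get
$$
\int\eta\rho\Big(\mathcal D(Y)+\frac{k\mu}{2N}\Xi^2+\frac k2\Xi\Big)\le-\int\nabla\eta\cdot\Big(\beta J(Z)-\frac1y\Big(\frac e2+F(u)\Big)Z\Big).
$$
The gradient of $\eta$ is supported where $e^{-2R}\le u\le e^{-R}$. There $|\nabla\eta|\le C|\nabla u|/(Ru)$, and Lemma \ref{bounds} gives $\beta\le u/y\le CR$. So the right side is at most
$$
C\int_{\{0<u\le \exp(-R)\}}\Big(|DZ|+\frac{e}{u}+\frac{|F(u)|}{u}\Big)\frac{e}{u}.
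$$
By Lemmas \ref{reg} and \ref{reilly}, this tends to $0$ as $R\to\infty$. On the left side, the first two terms are nonnegative and the third is integrable. Monotone and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemmas \ref{zero} and \ref{ineq}, together with \eqref{alg} and $k\mu>0$, show that $\mathcal D(Y)=0$ and $\Xi=0$ almost everywhere in $\{u>0\}$. Then $\dv Y=N$, and so $DY=I$.

On a component $O$ of $\{u>0\}$, we thus have $Y=x-x_0$ for some $x_0\in\R^N$. Since $\Xi=0$, we get $2w=h=H_0^2(x-x_0)$, that is,
$$
u=Q(H_0(x-x_0))\qquad\text{in } O .
$$
The right side is positive on $\R^N$ and $u$ is continuous. Hence $O$ has no boundary point in $\Sigma$, and $O=\Sigma$.

The boundary condition gives $(x-x_0)\cdot\nu=0$, hence $x_0\cdot\nu=0$, almost everywhere on $\partial\Sigma$. So the characteristic function of $\Sigma$ has zero derivative in the direction $x_0$, which means $\Sigma+\R x_0=\Sigma$.

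Conversely, for such an $x_0$, the function $w=H_0^2(x-x_0)/2$ satisfies $A(\nabla w)=x-x_0$, which is tangent to $\partial\Sigma$. By \eqref{ode}, $\Phi(w)$ solves $(P_\Sigma)$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Here $w=\frac N2-\log u$. By Theorem \ref{T1}, $u$ is bounded and $|\nabla w|^2\le2w$. For large $|x'|$ we have $u\le \exp(-\frac12)$, and hence $\Delta u\ge u$. Comparison with a multiple of $\exp(-|x'|)$ gives $u\le C\exp(-|x'|)$.

Differentiating $\Delta w=N+|\nabla w|^2-2w$, we see that $z_i=x_i-\partial_iw$ satisfies
$$
\dv(u^2\nabla z_i)=0 .
$$
For $i\le m$, we have $u^2z_i^2\le2u^2(|x'|^2+2w)\le C\exp(-|x'|)$. We now follow the Liouville argument of Berestycki, Caffarelli and Nirenberg \cite{BCN}. Test the equation with $z_i$ times the square of a cut-off function, and remove the cut-off in $x'$ using the decay. For every $\eta\in C_0^\infty(\R^n)$, this gives
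$$
\int_{\R^N}\eta(x'')^2u^2|\nabla z_i|^2\,dx\le4\int_{\R^N}u^2z_i^2|\nabla\eta|^2\,dx\le C\int_{\R^n}|\nabla\eta|^2\,dx'' .
$$
Since $n\le2$, we can choose $\eta=1$ on any given ball with the last integral arbitrarily small. Hence $z_1,\dots,z_m$ are constant, and $w-|x'-x_0'|^2/2$ depends only on $x''$ for some $x_0'$. This is the stated factorization, and substitution shows that $v$ solves $(P)$ in $\R^n$.

If $n=1$, the quantity $\frac12(v')^2+F(v)$ is constant. It cannot be positive, since $v$ would then reach $0$. If it is zero, $v$ is a Gausson. If it is negative, $v$ is periodic or identically $1$. \qed

\end{document}
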